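# Reflexive spaces with no 2-rotund renorming and no renorming with normal structure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct in ZFC a reflexive Banach space $T$ of density $\aleph_1$ with an unconditional basis and the following two properties. No nonseparable subspace of $T$ has an equivalent 2-rotund norm. No nonseparable subspace of $T^*$ has an equivalent norm with normal structure. Thus V. D. Milman's proposed characterization of reflexivity, proved for separable spaces by Odell and Schlumprecht, is false in general. We also determine exactly which of Causey's ordinal classes of reflexive spaces guarantee each of the two renormings.

## 1. Introduction

Banach spaces are real and subspaces are closed. By Enflo's theorem [E], a space is superreflexive exactly when it has an equivalent uniformly convex norm. It is a classical problem to find a corresponding description of reflexivity.

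Causey [C1] introduced an ordinal scale between the two notions. Call $(x_i)_{i=1}^n\subset B_X$ *convexly $\varepsilon$-separated* if
$$\operatorname{dist}\big(\operatorname{conv}(x_i)_{i\le m},\operatorname{conv}(x_i)_{i>m}\big)\ge\varepsilon\qquad(1\le m<n).$$
Let $j(X,\varepsilon)$ be the order of the tree of these sequences. The *James index* is $\mathcal J(X)=\sup_{\varepsilon>0}j(X,\varepsilon)$. The space $X$ is reflexive exactly when $\mathcal J(X)$ is an ordinal, and superreflexive exactly when $\mathcal J(X)\le\omega$. The bounds $\mathcal J\le\omega^{\omega^\xi}$ define closed operator ideals.

We study what survives of Enflo's theorem along this scale, for two standard weakenings of uniform convexity.

### Previous results

A norm is *2-rotund* (2R) if every sequence in the unit ball with $\lim_{m,n}\|x_m+x_n\|=2$ converges in norm. Such a norm forces reflexivity. In 1971 Milman [M] proposed that, conversely, every reflexive space has an equivalent 2R norm.

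- Odell and Schlumprecht [OS] proved this for separable spaces.
- Hájek and Johanis [HJ] proved it in general with weak convergence in place of norm convergence.
- Dilworth and Kutzarova [DK] proved it for certain generalized Baernstein spaces $B(\mathcal F)$, defined in Section 6, and for all duals $B(\mathcal F)^*$. They record the general problem as open and ask it for all $B(\mathcal F)$ [DK, Question 2].

A space has *normal structure* [BM] if every bounded convex set $C$ with more than one point contains a point $y$ with $\sup_{z\in C}\|y-z\|<\operatorname{diam}C$.

- Every separable space has an equivalent norm that is uniformly convex in every direction, and hence has normal structure [Z, DJS].
- For uncountable $\Gamma$, the space $c_0(\Gamma)$ has no renorming with normal structure [Ld].
- Kutzarova and Troyanski [KT] found a reflexive space with no equivalent norm that is uniformly convex in every direction.

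To my knowledge, it has remained open whether every reflexive space can be renormed to have normal structure.

### New results

Both questions have negative answers. Let $\mathbb N=\{1,2,\dots\}$. A *Schreier set* is a nonempty finite $I\subset\mathbb N$ with $|I|\le\min I$. Consider the following properties of a norm.

**(L)** There are unit vectors $x_k$ and numbers $\varepsilon_n\to0$ such that
$$\Big\|\sum_{k\in I}b_kx_k\Big\|\ge(1-\varepsilon_{\min I})\sum_{k\in I}|b_k|$$
for all Schreier sets $I$ and all scalars $b_k$.

**(C)** There are vectors $y_k$ with $\|y_k\|\to1$ such that
$$\Big\|\sum_{k\in I}b_ky_k\Big\|\le\max_{k\in I}|b_k|$$
for all Schreier sets $I$ and all scalars $b_k$.

Property (L) gives a spreading model isometric to $\ell_1$. A norm with (L) is not 2R, since $\|x_k\pm x_l\|\to2$ as $k<l$ tend to infinity.

A norm with (C) fails normal structure. Indeed, $C=\operatorname{conv}\{y_k:k\ge2\}$ has diameter at most 1. For $y\in C$ and large $l$ we have $\|y_l+y\|\le1$, so $\|y_l-y\|\ge2\|y_l\|-1\to1$.

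**Theorem A.** *There is a reflexive space $T$ of density $\aleph_1$ with a 1-unconditional basis such that:*

1. *every equivalent norm on every nonseparable subspace of $T$ has (L);*
2. *every equivalent norm on every nonseparable subspace of $T^*$ has (C).*

Together with the separable results above, this shows that a subspace of $T$ has a 2R renorming if and only if it is separable. The same holds for subspaces of $T^*$ and normal structure. The space $T\oplus T^*$ has neither renorming.

**Theorem B.**

1. *There is a generalized Baernstein space $B(\mathcal F)$ with $\mathcal J(B(\mathcal F))\le\omega^\omega$ and no equivalent 2R norm.*
2. *Every Banach space $X$, of any density, with $\mathcal J(X)<\omega_1$ has an equivalent norm with normal structure.*
3. *There is a generalized Baernstein space $B(\mathcal G)$ such that $\mathcal J(B(\mathcal G)^*)\le\omega_1^{\,\omega}$ and $B(\mathcal G)^*$ has no equivalent norm with normal structure.*

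All powers are ordinal powers.

**Corollary C.** *Let $\xi$ be an ordinal.*

1. *All spaces with $\mathcal J(X)\le\omega^{\omega^\xi}$ have a 2R renorming if and only if $\xi=0$.*
2. *All such spaces have a renorming with normal structure if and only if $\xi\le\omega_1$.*

*Proof.* Part 1 follows from Enflo's theorem and Theorem B(1). For part 2, note that $\omega^{\omega^{\omega_1}}=\omega_1$ and $\omega^{\omega^{\omega_1+1}}=\omega_1^{\,\omega}$. Moreover $\mathcal J(X)\ne\omega_1$, since for reflexive $X$ it is the supremum of the countably many successor ordinals $j(X,1/n)$. Now apply Theorem B(2) and B(3). ∎

### Method

James's non-distortion argument [J] selects blocks that are almost extremal for a given norm. Over an uncountable index set the extremal values stabilize, as in the known arguments for $c_0(\Gamma)$ [DJS, Ld]. Those arguments rely on adding arbitrarily many blocks, which a reflexive space does not permit.

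The new ingredient is a compact family of finite subsets of $\omega_1$ in which almost extremal blocks can still be joined along Schreier sets. It is built from injections $\beta\to\mathbb N$, a basic device in the combinatorics of $\omega_1$ [To]. For earlier uses of compact families on uncountable sets, see [KT, LT]. The norm of $T$ follows the Figiel–Johnson form of Tsirelson's construction [FJ].

Sections 2–4 prove Theorem A. Sections 5 and 6 prove Theorem B.

## 2. A compact family on $\omega_1$

For nonempty sets of ordinals, $a<b$ means that every element of $a$ is smaller than every element of $b$.

A *rule* $Q$ assigns a finite set $Q(\beta,\gamma,p)\subset\beta$ to all $\gamma<\beta<\omega_1$ and $p\in\mathbb N$, and these sets increase with $p$.

Fix a rule $Q$ and $\Lambda\in\{\omega,\omega_1\}$. We define families $\mathcal F_\delta=\mathcal F_\delta(Q,\Lambda)$, $\delta<\Lambda$, of finite subsets of $\omega_1$, by recursion on cardinality. Sets with at most one element belong to every $\mathcal F_\delta$. If $|s|\ge2$, a *splitting* of $s$ is a triple $(a,b,\gamma)$ with $\gamma<\Lambda$ such that:

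- $s=a\cup b$, where $a<b$ are nonempty members of $\mathcal F_{\gamma+1}$;
- $\gamma<\min b$;
- $a\cap Q(\beta,\gamma,|s|)=\emptyset$ for every $\beta\in b$.

We put $s\in\mathcal F_\delta$ if and only if $s$ has a splitting with $\gamma\ge\delta$. The families clearly decrease as $\delta$ increases.

**Lemma 1.** *Each $\mathcal F_\delta$ is hereditary, that is, closed under taking subsets. If $(a,b,\gamma)$ is a splitting of $s$ and $s'\subset s$ meets both $a$ and $b$, then $(a\cap s',b\cap s',\gamma)$ is a splitting of $s'$.*

*Proof.* Use induction on $|s|$. The second assertion follows from the inductive hypothesis for $a$ and $b$ and the monotonicity of $Q$ in $p$. Any other subset of $s$ lies in $a$ or in $b$, and so belongs to $\mathcal F_{\gamma+1}$. Thus all subsets of $s$ belong to $\mathcal F_\gamma$. ∎

**Lemma 2.** *Let $\delta<\Lambda$. For each $k\in\mathbb N$, let $\mathcal B_k\subset\mathcal F_{\delta+2k}$ be an uncountable family of pairwise disjoint nonempty sets. Then there are $s_k\in\mathcal B_k$ with $s_1<s_2<\cdots$ such that*
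$$\bigcup_{k\in I}s_k\in\mathcal F_{\delta+\min I}\quad\text{for every Schreier set }I.$$

*Proof.* A countable set meets only countably many members of $\mathcal B_k$. So we may assume that all members of $\mathcal B_k$ lie above $\delta+\omega$ and have the same size $p_k$. For $t\in\mathcal B_l$, define the finite set
$$q_l(t)=\bigcup_{\beta\in t}\ \bigcup_{0\le n\le2l}Q(\beta,\delta+n,p_1+\dots+p_l).$$
Write $s\lhd_l t$ if $s<t$ and $s\cap q_l(t)=\emptyset$.

Fix $l\ge2$. We claim that for all but finitely many $s\in\mathcal B_1$, there are uncountably many $t\in\mathcal B_l$ with $s\lhd_l t$. Otherwise, take a countably infinite family $\mathcal A$ of exceptions. There is then $t\in\mathcal B_l$ above $\bigcup\mathcal A$ such that $s\lhd_l t$ fails for all $s\in\mathcal A$. So infinitely many disjoint sets meet the finite set $q_l(t)$, which is impossible.

Choose $s_1\in\mathcal B_1$ that is not an exception for any $l$. For $l\ge2$, replace $\mathcal B_l$ by the uncountable family $\{t\in\mathcal B_l:s_1\lhd_l t\}$. Repeat the argument with $\mathcal B_2$, and continue. We obtain $s_k\in\mathcal B_k$ with $s_k\lhd_l s_l$ whenever $k<l$.

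Let $I=\{k_1<\dots<k_m\}$ with $m\le k_1$, and put $t_j=s_{k_1}\cup\dots\cup s_{k_j}$. We show by induction that
$$t_j\in\mathcal F_{\delta+(2k_1-j+1)}.$$
This holds for $j=1$. Suppose it holds for some $j<m$, and put $\gamma=\delta+(2k_1-j)$ and $l=k_{j+1}$. Both $t_j$ and $s_l$ belong to $\mathcal F_{\gamma+1}$, and $\gamma<\min s_l$. Also $t_j$ misses $q_l(s_l)$, and $|t_{j+1}|\le p_1+\dots+p_l$. Hence $(t_j,s_l,\gamma)$ is a splitting of $t_{j+1}$. This completes the induction. Since $2k_1-m+1\ge k_1$, the lemma follows. ∎

We now choose a rule for which the family is compact. Fix injections $h_\beta:\beta\to\mathbb N$ for $\beta<\omega_1$, and let
$$Q_0(\beta,\gamma,p)=\{\alpha<\beta:h_\beta(\alpha)<p+h_\beta(\gamma)\}.$$
Put
$$\mathcal F=\mathcal F_0(Q_0,\omega),\qquad \mathcal G=\mathcal F_0(Q_0,\omega_1).$$

**Lemma 3.** *There is an ordinal-valued function $\rho$ on $\mathcal F_0(Q_0,\Lambda)$ such that $\rho(\emptyset)=\omega\cdot\Lambda+1$ and $\rho(s')>\rho(s)$ whenever $s'\subsetneq s$. In particular, $\mathcal F$ and $\mathcal G$ contain no infinite strictly increasing chain, and they are compact subsets of $\{0,1\}^{\omega_1}$.*

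*Proof.* A splitting $(a,b,\gamma)$ of $s$ satisfies
$$h_\beta(\alpha)\ge|s|+h_\beta(\gamma)\qquad(\alpha\in a,\ \beta\in b).$$
Since each $h_\beta$ is injective, $s$ has only finitely many splittings. Give a splitting the value
$$\omega\cdot\gamma+\Big(\min_{\alpha\in a,\,\beta\in b}h_\beta(\alpha)-|s|\Big)<\omega\cdot\Lambda .$$
For $|s|\ge2$, let $\rho(s)$ be the largest value of a splitting of $s$. Give singletons the rank $\omega\cdot\Lambda$, and $\emptyset$ the rank $\omega\cdot\Lambda+1$.

It remains to consider $s'\subsetneq s$ with $|s'|\ge2$. Let $(a,b,\gamma)$ attain $\rho(s)$. If $s'$ meets both $a$ and $b$, the induced splitting of $s'$ has a strictly larger value. Otherwise $s'\in\mathcal F_{\gamma+1}$, and so $\rho(s')\ge\omega\cdot(\gamma+1)>\rho(s)$.

Finally, a hereditary family of finite sets with no infinite strictly increasing chain is closed in $\{0,1\}^{\omega_1}$. ∎

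## 3. From isomorphic estimates to (L) and (C)

**Proposition 4.** *Let $Q$ be any rule, let $\mathcal F_\delta=\mathcal F_\delta(Q,\Lambda)$, and let $(u_\alpha)_{\alpha<\omega_1}$ be vectors in a Banach space $Y$ with $0<\inf\|u_\alpha\|\le\sup\|u_\alpha\|<\infty$.*

1. *Suppose there is $c>0$ with $\|\sum_{\alpha\in s}a_\alpha u_\alpha\|\ge c\sum_{\alpha\in s}|a_\alpha|$ for all $s\in\mathcal F_0$ and all scalars. Then every equivalent norm on $Y$ has (L).*
2. *Suppose $\Lambda=\omega_1$, and there is $C$ with $\|\sum_{\alpha\in s}a_\alpha u_\alpha\|\le C\max_{\alpha\in s}|a_\alpha|$ for all nonempty $s\in\mathcal F_0$ and all scalars. Then every equivalent norm on $Y$ has (C).*

*Proof.* The hypotheses survive renorming, so it suffices to treat the given norm. We use the fact that a monotone real function on $\omega_1$ is eventually constant.

(1) For $n<\omega$ and $\gamma<\omega_1$, let
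$$r(n,\gamma)=\inf\Big\{\Big\|\sum_{\alpha\in s}a_\alpha u_\alpha\Big\|:\ s\in\mathcal F_n,\ s\subset[\gamma,\omega_1),\ \sum_{\alpha\in s}|a_\alpha|=1\Big\}.$$
This function is nondecreasing in each variable, with values in $[c,\sup\|u_\alpha\|]$. Choose $\gamma_0$ such that, for every $n$, it has a constant value $r_n$ for $\gamma\ge\gamma_0$. Let $r=\lim r_n$.

By transfinite recursion, choose for each $k$ an uncountable family $\mathcal B_k\subset\mathcal F_{2k}$ of disjoint subsets of $[\gamma_0,\omega_1)$, so that each $s\in\mathcal B_k$ carries a vector
$$v_{k,s}=\sum_{\alpha\in s}a_\alpha u_\alpha,\qquad\sum_{\alpha\in s}|a_\alpha|=1,\qquad\|v_{k,s}\|<r+1/k.$$
Apply Lemma 2 with $\delta=0$, and put $v_k=v_{k,s_k}$. If $I$ is a Schreier set with minimum $n$, then $\bigcup_{k\in I}s_k\in\mathcal F_n$. Hence
$$\Big\|\sum_{k\in I}b_kv_k\Big\|\ge r_n\sum_{k\in I}|b_k|.$$
So $x_k=v_k/\|v_k\|$ satisfies (L) with $1-\varepsilon_n=r_n/(r+1/n)$.

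(2) For $\gamma<\omega_1$, let
$$R(\gamma)=\sup\Big\{\Big\|\sum_{\alpha\in s}a_\alpha u_\alpha\Big\|:\ s\in\mathcal F_\gamma,\ s\subset[\gamma,\omega_1),\ |a_\alpha|\le1\Big\}.$$
This function is nonincreasing, with values in $[\inf\|u_\alpha\|,C]$. So it has a constant value $R>0$ on some interval $[\delta,\omega_1)$.

Choose for each $k$ an uncountable family $\mathcal B_k\subset\mathcal F_{\delta+2k}$ of disjoint subsets of $[\delta,\omega_1)$, so that each $s\in\mathcal B_k$ carries a vector
$$v_{k,s}=\sum_{\alpha\in s}a_\alpha u_\alpha,\qquad|a_\alpha|\le1,\qquad\|v_{k,s}\|>R(1-1/k).$$
Apply Lemma 2 and put $y_k=v_{k,s_k}/R$. For every Schreier set $I$, the set $\bigcup_{k\in I}s_k$ belongs to $\mathcal F_\delta$ and lies in $[\delta,\omega_1)$. Since $R(\delta)=R$, the sequence $(y_k)$ satisfies (C). ∎

## 4. Proof of Theorem A

Write $e_\alpha$, $e_\alpha^*$ and $P_E$ for the unit vectors, coordinate functionals and coordinate projections. A *transversal* of a family of disjoint sets consists of one point from each set.

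### The space

Call a sequence $E_1<\dots<E_m$ of nonempty finite subsets of $\omega_1$ *admissible* if $m\le2$, or if all its transversals belong to $\mathcal G$. Admissibility is preserved by deleting or shrinking the sets.

Let $K$ be the smallest subset of $c_{00}(\omega_1)$ with the following properties:

- $K$ contains $0$ and all $\pm e_\alpha^*$;
- $K$ contains $\frac23(f_1+\dots+f_m)$ whenever $f_1,\dots,f_m\in K$ have admissible supports.

By induction, $K$ is closed under coordinate projections and coordinatewise changes of sign. Let $T$ be the completion of $c_{00}(\omega_1)$ under $\|x\|=\sup_{f\in K}f(x)$. Then $(e_\alpha)$ is a normalized 1-unconditional basis of $T$.

For admissible $(E_i)$ we have
$$\|x\|\ge\tfrac23\sum_i\|P_{E_i}x\|.\tag{1}$$
By duality, if $f_i\in T^*$ is supported in $E_i$, then
$$\Big\|\sum_if_i\Big\|\le\tfrac32\max_i\|f_i\|.\tag{2}$$

**Lemma 5.** *$T$ is reflexive.*

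*Proof.* Call a sequence *successive* if its supports are finite and satisfy $\operatorname{supp}x_1<\operatorname{supp}x_2<\cdots$. We prove two facts.

*(i) A successive sequence with $\inf\|x_n\|>0$ has unbounded partial sums.*

Repeated use of (1) with two sets gives $\|x_1+\dots+x_{2^k}\|\ge(4/3)^k\inf\|x_n\|$.

*(ii) Every bounded successive sequence is weakly null.*

Otherwise, by unconditionality, some successive sequence is equivalent to the basis of $\ell_1$. James's blocking argument [J] then gives a normalized successive sequence $(x_n)$ with $\|\sum a_nx_n\|\ge\frac34\sum|a_n|$. Some functional in $B_{T^*}$ therefore equals $3/4$ at every $x_n$.

Let $\overline K$ be the weak\* closure of $K$. Since $T$ embeds isometrically in $C(\overline K)$, this functional is represented by a measure on $\overline K$ of norm at most 1. By Fatou's lemma, some $f\in\overline K$ satisfies $\limsup|f(x_n)|>2/3$. Passing to a subsequence, assume that $|f(x_n)|>2/3$ for all $n$.

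Fix $N\ge3$, and choose $g\in K$ with $|g(x_n)|>2/3$ for $n\le N$. Then $g=\frac23(g_1+\dots+g_m)$, where the $g_i\in K$ have admissible supports. For each $n\le N$, the support of $x_n$ must meet the supports of at least two of the $g_i$. Let $i(n)$ be the largest such index. Then $i(1)<\dots<i(N)$, and in particular $m\ge3$. Choosing a point from each set $\operatorname{supp}x_n\cap\operatorname{supp}g_{i(n)}$ gives a transversal of $(\operatorname{supp}x_n)_{n\le N}$ that belongs to $\mathcal G$.

Since $N$ is arbitrary and the supports are finite, König's lemma gives an infinite strictly increasing chain in $\mathcal G$. This contradicts Lemma 3 and proves (ii).

We now show by induction that $T_\gamma=\overline{\operatorname{span}}\{e_\alpha:\alpha<\gamma\}$ is reflexive for every $\gamma<\omega_1$. The successor step is trivial. For a limit $\gamma$, choose $0=\gamma_0<\gamma_1<\cdots$ with supremum $\gamma$. The intervals $[\gamma_{n-1},\gamma_n)$ give an unconditional Schauder decomposition of $T_\gamma$ into reflexive spaces. By truncating blocks to finite supports, we see from (i) that it is boundedly complete, and from (ii) that it is shrinking. A space with a shrinking, boundedly complete Schauder decomposition into reflexive spaces is reflexive [S].

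Every separable subspace of $T$ lies in some $T_\gamma$. Hence $T$ is reflexive. ∎

### Nonseparable subspaces

Let $Y$ be a nonseparable subspace of $T$ or of $T^*$. For every $\gamma<\omega_1$, some nonzero vector of $Y$ vanishes on $[0,\gamma)$. Otherwise countably many functionals would separate the points of the reflexive space $Y$, and $Y$ would be separable.

All vectors of $T$ and $T^*$ have countable support. So there are unit vectors $u_\xi\in Y$, $\xi<\omega_1$, whose supports satisfy $S_\xi<S_\eta$ for $\xi<\eta$. Note that $\min S_\xi\ge\xi$. Choose finite sets
$$\emptyset=E_{\xi,0}\subset E_{\xi,1}\subset\dots\subset S_\xi\quad\text{with}\quad\|u_\xi-P_{E_{\xi,j}}u_\xi\|\le2^{-j}.$$
For $\gamma<\eta<\omega_1$ and $p\in\mathbb N$, define
$$Q(\eta,\gamma,p)=\{\xi<\eta:\ S_\xi\cap Q_0(\beta,\gamma,p)\ne\emptyset\text{ for some }\beta\in E_{\eta,p}\}.$$
These sets increase with $p$, and they are finite because the $S_\xi$ are disjoint. So $Q$ is a rule.

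**Lemma 6.** *Let $j\in\mathbb N$ and $s\in\mathcal F_\delta(Q,\omega_1)$. Then $s$ can be partitioned into possibly empty sets $s_1,\dots,s_j$ so that, for each $i$, every transversal of $(E_{\xi,j})_{\xi\in s_i}$ belongs to $\mathcal F_\delta(Q_0,\omega_1)$.*

*Proof.* Use induction on $|s|$, simultaneously for all $\delta$. If $|s|\le j$, use sets with at most one element.

Otherwise, take a splitting $(a,b,\gamma)$ of $s$ with $\gamma\ge\delta$. Partition $a$ and $b$ by the inductive hypothesis at level $\gamma+1$, and put $s_i=a_i\cup b_i$. A transversal for $s_i$ has the form $a'\cup b'$ with $a',b'\in\mathcal F_{\gamma+1}(Q_0,\omega_1)$. We may assume that both are nonempty. Then $a'<b'$ and $\gamma<\min b\le\min b'$.

Each $\beta\in b'$ lies in $E_{\eta,j}\subset E_{\eta,|s|}$ for some $\eta\in b$. Since $a$ misses $Q(\eta,\gamma,|s|)$, the set $a'$ misses $Q_0(\beta,\gamma,|s|)$. As $|a'\cup b'|\le|s|$, the triple $(a',b',\gamma)$ is a splitting for the rule $Q_0$. ∎

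Let $s\in\mathcal F_0(Q,\omega_1)$ be nonempty.

Suppose $Y\subset T$. By Lemma 6 with $j=1$, the sequence $(E_{\xi,1})_{\xi\in s}$ is admissible. So (1) gives
$$\Big\|\sum_{\xi\in s}a_\xi u_\xi\Big\|\ge\frac23\sum_{\xi\in s}|a_\xi|\,\|P_{E_{\xi,1}}u_\xi\|\ge\frac13\sum_{\xi\in s}|a_\xi|.$$

Suppose $Y\subset T^*$. Write $u_\xi=\sum_{j\ge1}u_{\xi,j}$, where $u_{\xi,j}=P_{E_{\xi,j}\setminus E_{\xi,j-1}}u_\xi$ has norm at most $2^{1-j}$. For each $j$, apply (2) to each of the $j$ parts given by Lemma 6. This yields
$$\Big\|\sum_{\xi\in s}a_\xi u_\xi\Big\|\le\frac32\sum_{j\ge1}j\,2^{1-j}\max_{\xi\in s}|a_\xi|=6\max_{\xi\in s}|a_\xi|.$$

Proposition 4 now gives both parts of Theorem A. ∎

## 5. Countable James index gives normal structure

Let $A\subset Z^*$ be weak\* compact. Let $s_\varepsilon(A)$ be the set of points of $A$ all of whose weak\* neighbourhoods $V$ satisfy $\operatorname{diam}(V\cap A)>\varepsilon$. Define $d_\varepsilon(A)$ in the same way, using only weak\* open half-spaces. Iterate both operations transfinitely, taking intersections at limit ordinals. The Szlenk index is
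$$\operatorname{Sz}(Z)=\sup_{\varepsilon>0}\min\{\eta:s_\varepsilon^\eta(B_{Z^*})=\emptyset\},$$
and $\operatorname{Dz}(Z)$ is defined likewise from $d_\varepsilon$.

We use Lancien's theorem [Lc]: *for any Banach space $Z$, if $\operatorname{Sz}(Z)<\omega_1$, then $\operatorname{Dz}(Z)<\omega_1$.*

**Lemma 7.** *If $X$ is reflexive, then $\operatorname{Sz}(X^*)\le\mathcal J(X)$.*

*Proof.* Fix $\varepsilon>0$ and put $A^\eta=s_\varepsilon^\eta(B_X)$. Call $(x_1,\dots,x_m)\subset B_X$ a *ladder* if there are $f_2,\dots,f_m\in B_{X^*}$ with $f_i(x_j)=0$ for $j<i$ and $f_i(x_j)>\varepsilon/5$ for $j\ge i$. Ladders are convexly $\varepsilon/5$-separated.

Suppose a ladder ends with $x_m\in A^{\eta+1}$. There is a net $(w_\lambda)$ in $A^\eta$ converging weakly to $x_m$ with $\|w_\lambda-x_m\|>\varepsilon/2$. Let $H=\operatorname{span}(x_1,\dots,x_m)$. Then
$$\liminf_\lambda\operatorname{dist}(w_\lambda,H)\ge\varepsilon/4.$$
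Otherwise, since $H$ is finite-dimensional, a subnet would lie in a closed ball of radius less than $\varepsilon/4$. That ball would also contain $x_m$, which is impossible.

We can therefore choose $x_{m+1}=w_\lambda$ with $\operatorname{dist}(x_{m+1},H)>\varepsilon/5$ and $f_i(x_{m+1})>\varepsilon/5$ for $2\le i\le m$. By Hahn–Banach, this extends the ladder.

By induction on $\eta$, every ladder ending in $A^\eta$ belongs to the $\eta$-th derived tree of the convexly $\varepsilon/5$-separated sequences. Hence $A^\eta\ne\emptyset$ implies $j(X,\varepsilon/5)>\eta$. ∎

**Proof of Theorem B(2).** Let $\mathcal J(X)<\omega_1$. Then $X$ is reflexive. The sets $D^\eta=d_{1/2}^\eta(B_X)$ are closed, convex and symmetric. By Lemma 7 and Lancien's theorem, $D^\eta=\emptyset$ for some countable $\eta$.

List the nonempty sets $D^\eta$ as $C_1,C_2,\dots$, allowing repetitions, and put $C_0=\{0\}$. Following Lancien's use of distances to derived sets, define
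$$\Phi(x)=\sum_{n\ge0}2^{-n}\operatorname{dist}(x,C_n)^2.$$
This function is even, convex and Lipschitz on bounded sets, and $\|x\|^2\le\Phi(x)\le2\|x\|^2$. Let $|\cdot|$ be the equivalent norm with unit ball $\{\Phi\le1\}$.

Suppose $|\cdot|$ fails normal structure. By the Brodskii–Milman criterion [BM], there is a sequence $(y_l)$ of $|\cdot|$-diameter 1 such that the $|\cdot|$-distance from $y_{l+1}$ to $\operatorname{conv}(y_1,\dots,y_l)$ tends to 1. Let $C$ be its closed convex hull. For every $y\in C$ we have $|y-y_l|\to1$, and hence $\Phi(y-y_l)\to1$. After passing to a subsequence and translating, we may assume that $y_l\to0$ weakly. Then $0\in C$.

Fix a free ultrafilter $\mathcal U$ on $\mathbb N$, and put
$$\tau_n(y)=\lim_{l\to\mathcal U}\operatorname{dist}(y-y_l,C_n).$$
These functions are nonnegative, convex and uniformly bounded on $C$, and $\sum_n2^{-n}\tau_n^2=1$ on $C$. For $y,y'\in C$,
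$$\tau_n\Big(\frac{y+y'}2\Big)^2\le\frac{\tau_n(y)^2+\tau_n(y')^2}2-\frac{(\tau_n(y)-\tau_n(y'))^2}4 .$$
Summing with the weights $2^{-n}$ shows that each $\tau_n$ is constant on $C$. The constant value of $\tau_0$ lies in $[1/\sqrt2,1]$.

We claim that $C\subset D^\eta$ for every $\eta$, which is a contradiction. For $\eta=0$, weak lower semicontinuity gives $\|y\|\le\tau_0(y)\le1$ for $y\in C$. Limit steps are immediate.

Suppose $C\subset D^\eta=C_n$. By symmetry $-y_l\in C_n$, so $\tau_n(0)=0$. Hence $\tau_n(y)=0$ for every $y\in C$. Given $y\in C$, we can thus choose $z_l\in D^\eta$ with $\|z_l-(y-y_l)\|\to0$ along $\mathcal U$. Along $\mathcal U$ we then have $z_l\to y$ weakly and $\|z_l-y\|\to\tau_0(0)>1/2$. So every open half-space containing $y$ meets $D^\eta$ in a set of diameter greater than $1/2$. That is, $y\in D^{\eta+1}$. ∎

## 6. The James index of Baernstein spaces

Let $\mathcal H$ be a compact hereditary family of finite subsets of $\omega_1$ that contains all singletons. The *generalized Baernstein space* $B=B(\mathcal H)$ is the completion of $c_{00}(\omega_1)$ under
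$$\|x\|^2=\sup\Big\{\sum_i\Big(\sum_{\alpha\in s_i}|x(\alpha)|\Big)^2:\ s_1,\dots,s_n\in\mathcal H\text{ pairwise disjoint}\Big\}.$$
It is reflexive [DK]. Its basis is 1-unconditional, and
$$\|x+y\|^2\ge\|x\|^2+\|y\|^2\quad\text{for disjointly supported }x,y\in B.\tag{3}$$

**Proposition 8.** *Let $\Omega=\omega^{\omega^\xi}$ with $\xi\ge1$. Suppose there is $\rho:\mathcal H\to\Omega$ with $\rho(s')>\rho(s)$ whenever $s'\subsetneq s$. Then $\mathcal J(B)\le\Omega$ and $\mathcal J(B^*)\le\Omega$.*

**Proof of Theorem B(1) and B(3), given Proposition 8.** The basis of $B(\mathcal F)$ satisfies the hypothesis of Proposition 4(1) with $c=1$. The coordinate functionals in $B(\mathcal G)^*$ satisfy that of Proposition 4(2) with $C=1$. This excludes the two renormings. By Lemma 3, the ranks of $\mathcal F$ and $\mathcal G$ are bounded by $\omega^2+1$ and $\omega_1+1$ respectively. Proposition 8 gives the stated index bounds. ∎

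### Results used in the proof of Proposition 8

The ordinals below $\Omega$ are closed under multiplication. We use the following results of Causey.

**(S)** [C2, Theorem 1.1] For a nonempty scattered compact space $L$, the index $\operatorname{Sz}(C(L))$ is the least power of $\omega$ that is at least the Cantor–Bendixson index of $L$.

Let $\mathcal M_\zeta$ be the tree of order $\zeta$, without the empty sequence, from [C1, Section 5]. A map between trees is *monotone* if it preserves the strict order $\prec$. There is a monotone map from one well-founded tree of this kind into another exactly when the order of the first is at most that of the second.

**(R1)** [C1, Proposition 5.2(iii)] If $\zeta$ is a power of $\omega$, every finite colouring of $\mathcal M_\zeta$ is constant on the range of some monotone map $\mathcal M_\zeta\to\mathcal M_\zeta$.

**(R2)** [C1, Corollary 5.9] Colour the triples $s\prec t\preceq v$ in $\mathcal M_\Omega$, with $v$ maximal, using finitely many colours. Then there are a monotone self-map $\theta$ of $\mathcal M_\Omega$ and a self-map $\varphi$ of its set of maximal nodes, with $\theta v\preceq\varphi v$, such that all triples $(\theta s,\theta t,\varphi v)$ have the same colour.

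For $c>0$, let $\mathcal D_c$ be the tree of finite sequences $(D_1,\dots,D_m)$ of pairwise disjoint finite subsets of $\omega_1$ for which some $f\in B_{B^*}$ satisfies $\|P_{D_i}f\|\ge c$ for all $i$.

**Lemma 9.** *Under the hypotheses of Proposition 8, the order of $\mathcal D_c$ is less than $\Omega$.*

*Proof.* The supersets of $s$ form a neighbourhood of $s$ in $\mathcal H$. By induction, every member $s$ of the $\eta$-th Cantor–Bendixson derivative of $\mathcal H$ has $\rho(s)\ge\eta$. So (S) gives $\operatorname{Sz}(C(\mathcal H))<\Omega$.

For finite $D$, the set $U_D=\{s\in\mathcal H:s\cap D\ne\emptyset\}$ is clopen. For $\sigma=(D_1,\dots,D_m)\in\mathcal D_c$, consider the weak\* compact set
$$W(\sigma)=\{\nu\in B_{C(\mathcal H)^*}:\nu(U_{D_i})\ge c^2\text{ for all }i\}.$$

We first show that $W(\sigma)\ne\emptyset$. A witness $f$ for $\sigma$ may be taken finitely supported. It is then a convex combination of functionals $g=\sum_k\lambda_kg_k$, where $\sum\lambda_k^2\le1$, the supports $s_k$ of the $g_k$ are disjoint members of $\mathcal H$, and $g_k$ has values $\pm1$ on $s_k$. Let $\nu_g$ put mass $\lambda_k^2$ at $s_k$. By Cauchy–Schwarz, $\|P_Dg\|^2\le\nu_g(U_D)$ for every $D$. Since $\|P_D\cdot\|^2$ is convex, the corresponding convex combination of the $\nu_g$ belongs to $W(\sigma)$.

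Put $A^\eta=s_{c^2/2}^\eta(B_{C(\mathcal H)^*})$, and write $\mathcal D_c^\zeta$ for the derived trees. We claim that
$$\sigma\in\mathcal D_c^{\omega\cdot\eta}\ \Longrightarrow\ W(\sigma)\cap A^\eta\ne\emptyset.$$
The case $\eta=0$ has just been proved, and limit steps follow from compactness.

Let $\sigma\in\mathcal D_c^{\omega\cdot\eta+\omega}$. Then $\sigma$ has arbitrarily long extensions in $\mathcal D_c^{\omega\cdot\eta}$. In a long enough extension, one of the new terms misses any prescribed finite set. The tree $\mathcal D_c$ is closed under subsequences, and by induction so are its derived trees. Hence there are pairwise disjoint sets $H_1,H_2,\dots$ with $(\sigma,H_n)\in\mathcal D_c^{\omega\cdot\eta}$.

Choose $\nu_n\in W(\sigma,H_n)\cap A^\eta$, and let $\nu\in W(\sigma)\cap A^\eta$ be a weak\* cluster point. Members of $\mathcal H$ are finite, so $\nu(U_{H_n})\to0$ by dominated convergence. Therefore $\liminf\|\nu_n-\nu\|\ge c^2$, and $\nu\in A^{\eta+1}$. This proves the claim.

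It follows that $\mathcal D_c$ has order at most $\omega\cdot\operatorname{Sz}(C(\mathcal H))<\Omega$. ∎

**Proof of Proposition 8.** Let $Z$ be $B$ or $B^*$, and suppose that $j(Z,2\varepsilon)>\Omega$ for some $\varepsilon\in(0,1)$. After a perturbation, there are finitely supported vectors $z_t\in B_Z$, $t\in\mathcal M_\Omega$, that are convexly $\varepsilon$-separated along every chain.

For $t\preceq v$ with $v$ maximal, choose $g_{t,v}\in B_{Z^*}$ with
$$g_{t,v}(z_s-z_u)\ge\varepsilon\qquad(s\preceq t\prec u\preceq v).\tag{4}$$
Choose finite sets $E_t\supset\operatorname{supp}z_t$ with $E_s\subsetneq E_t$ whenever $s\prec t$. Put $\kappa=\varepsilon/10$ and $c=\varepsilon/12$.

If $Z=B$, colour the triple $(s,t,v)$ by $\lfloor\kappa^{-2}\|P_{E_s}z_t\|^2\rfloor$. If $Z=B^*$, colour it by the pair
$$\big(\lfloor\kappa^{-2}\|P_{E_s}g_{t,v}\|^2\rfloor,\ \lfloor\kappa^{-2}\|P_{E_t}g_{s,v}\|^2\rfloor\big).$$
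Apply (R2), and replace $z_t,E_t,g_{t,v}$ by $z_{\theta t},E_{\theta t},g_{\theta t,\varphi v}$. This preserves the properties above and makes the colouring constant. By (3), we obtain the following estimates.

If $Z=B$, then
$$\|P_{E_s\setminus E_r}z_t\|\le\kappa\qquad(r\preceq s\prec t).\tag{5}$$
If $Z=B^*$, then
$$\|P_{E_s\setminus E_r}g_{t,v}\|\le\kappa,\quad\|P_{E_w\setminus E_u}g_{t,v}\|\le\kappa\qquad(r\preceq s\prec t\prec u\preceq w\preceq v).\tag{6}$$

By Lemma 9, there is an infinite power $\zeta<\Omega$ of $\omega$ that exceeds the order of $\mathcal D_c$. Fix a node $r$ whose proper extensions form a tree of order at least $\zeta$. The set $P_{E_r}B_Z$ is norm compact. So (R1) gives a monotone map $\psi$ from $\mathcal M_\zeta$ into these extensions such that
$$\|P_{E_r}(z_s-z_t)\|\le\kappa\qquad(s,t\in\operatorname{range}\psi).\tag{7}$$

*Claim. If $t_1\prec\dots\prec t_{3m}$ lie in the range of $\psi$, then $(E_{t_{3i}}\setminus E_{t_{3i-2}})_{i=1}^m\in\mathcal D_c$.*

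Fix a maximal node $v\succeq t_{3m}$.

*Case $Z=B^*$.* Put $s=t_{3i-2}$, $t=t_{3i-1}$, $u=t_{3i}$ and $w=t_{3m}$. Split $z_s-z_w$ over the four sets
$$E_r,\qquad E_s\setminus E_r,\qquad E_u\setminus E_s,\qquad E_w\setminus E_u.$$
By (4), (6) and (7),
$$\varepsilon\le g_{t,v}(z_s-z_w)\le\kappa+2\kappa+\|P_{E_u\setminus E_s}z_w\|+2\kappa.$$
So $\|P_{E_u\setminus E_s}z_w\|\ge\varepsilon/2$ for every $i$, and $f=z_w$ witnesses the claim.

*Case $Z=B$.* Put $n=3m$, $t_0=r$ and $D_i=E_{t_i}\setminus E_{t_{i-1}}$. Let $g_k=g_{t_k,v}$ for $0<k<n$, and let $g_0=g_n=0$. By (4), (5) and (7),
$$\|P_{D_i}g_k\|+\|P_{D_j}g_k\|\ge\varepsilon-3\kappa\ge\varepsilon/2\qquad(1\le i\le k<j\le n).$$
Thus, for each $0\le k\le n$, at least one of the following holds:

- (a) $\|P_{D_i}g_k\|\ge\varepsilon/4$ for all $1\le i\le k$;
- (b) $\|P_{D_j}g_k\|\ge\varepsilon/4$ for all $k<j\le n$.

Statement (b) fails for $k=0$ and holds vacuously for $k=n$. Let $k$ be the least index for which (b) holds. Then (a) holds for $k-1$. Pick $\alpha\in D_k$ and put
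$$f=\tfrac13\big(|g_{k-1}|+|g_k|+e_\alpha^*\big)\in B_{B^*},$$
with absolute values taken coordinatewise. Then $\|P_{D_i}f\|\ge c$ for all $i\le n$. Since $D_{3i}\subset E_{t_{3i}}\setminus E_{t_{3i-2}}$, the claim follows.

Finally, replace each node of $\mathcal M_\zeta$ by a chain of three nodes. The resulting tree has order $3\cdot\zeta=\zeta$ [C1, Section 5.1], so it maps monotonically into $\mathcal M_\zeta$. Composing with $\psi$ and applying the claim gives a monotone map from $\mathcal M_\zeta$ into $\mathcal D_c\setminus\{\emptyset\}$. Hence $\mathcal D_c$ has order at least $\zeta$, contradicting the choice of $\zeta$. ∎

**Remark.** Among reflexive spaces, neither renorming property implies the other, and neither passes to duals. Every $B(\mathcal H)^*$ has a 2R renorming [DK]. Every $B(\mathcal H)$ maps injectively and continuously into $\ell_2(\omega_1)$, so it has a renorming with normal structure by [Ld]. The spaces $B(\mathcal F)$ and $B(\mathcal G)^*$ therefore give all four counterexamples.

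## References

[BM] M. S. Brodskii and D. P. Milman, *On the center of a convex set*, Dokl. Akad. Nauk SSSR 59 (1948), 837–840.

[C1] R. M. Causey, *An ordinal index characterizing weak compactness of operators*, arXiv:1508.02065.

[C2] R. M. Causey, *Szlenk and $w^*$-dentability indices of $C(K)$*, arXiv:1605.01969.

[DJS] M. M. Day, R. C. James and S. Swaminathan, *Normed linear spaces that are uniformly convex in every direction*, Canad. J. Math. 23 (1971), 1051–1059.

[DK] S. J. Dilworth and D. Kutzarova, *2-rotund norms for generalized Baernstein spaces and their duals*, arXiv:2311.17014.

[E] P. Enflo, *Banach spaces which can be given an equivalent uniformly convex norm*, Israel J. Math. 13 (1972), 281–288.

[FJ] T. Figiel and W. B. Johnson, *A uniformly convex Banach space which contains no $\ell_p$*, Compositio Math. 29 (1974), 179–190.

[HJ] P. Hájek and M. Johanis, *Characterization of reflexivity by equivalent renorming*, J. Funct. Anal. 211 (2004), 163–172.

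[J] R. C. James, *Uniformly non-square Banach spaces*, Ann. of Math. 80 (1964), 542–550.

[KT] D. Kutzarova and S. Troyanski, *Reflexive Banach spaces without equivalent norms which are uniformly convex or uniformly differentiable in every direction*, Studia Math. 72 (1982), 91–95.

[Lc] G. Lancien, *On the Szlenk index and the weak\*-dentability index*, Quart. J. Math. Oxford 47 (1996), 59–71.

[Ld] T. Landes, *Permanence properties of normal structure*, Pacific J. Math. 110 (1984), 125–143.

[LT] J. Lopez-Abad and S. Todorcevic, *Positional graphs and conditional structure of weakly null sequences*, Adv. Math. 242 (2013), 163–186.

[M] V. D. Milman, *Geometric theory of Banach spaces, II*, Russian Math. Surveys 26 (1971), no. 6.

[OS] E. Odell and Th. Schlumprecht, *Asymptotic properties of Banach spaces under renormings*, J. Amer. Math. Soc. 11 (1998), 175–188.

[S] B. L. Sanders, *Decompositions and reflexivity in Banach spaces*, Proc. Amer. Math. Soc. 16 (1965), 204–208.

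[To] S. Todorcevic, *Walks on Ordinals and Their Characteristics*, Birkhäuser, 2007.

[Z] V. Zizler, *On some rotundity and smoothness properties of Banach spaces*, Dissertationes Math. 87 (1971).
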